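\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}

\numberwithin{thm}{section} \numberwithin{pro}{section}
\numberwithin{lem}{section} \numberwithin{dfn}{section}
\numberwithin{rem}{section} \numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\sph}{\mathbb S}
\newcommand{\pt}{\partial_t}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{Noncompact Ancient Solutions of Flows by Powers of the Gauss Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $F$ parametrize a convex hypersurface in $\R^{n+1}$, $n\ge1$, with inward unit normal $\nu$ and Gauss curvature $K$. Given a power $\alpha>0$ and a smooth positive function $\psi$ on $\sph^n$, we move the hypersurface by
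\begin{equation}\label{flow}
\langle \pt F,\nu\rangle=\psi(-\nu)\,K^\alpha .
\end{equation}
The flow is \emph{isotropic} if $\psi=1$. Up to tangential motion, the isotropic flow with $\alpha=\frac1{n+2}$ is the affine normal flow.

By work of Tso \cite{tso}, Chow \cite{chow85} and Andrews \cite{andrews00}, closed hypersurfaces of positive curvature contract to points under (\ref{flow}). In \cite{lt}, Loftin and Tsui extended the affine normal flow to noncompact convex hypersurfaces by exhausting them from the inside. They proved that its ancient solutions, apart from the stationary ones enclosing a line, are shrinking ellipsoids and translating paraboloids. Their argument, which needs $n\ge2$, uses an estimate of Andrews \cite{andrews96} to show that the cubic form vanishes. Closed curves were later treated by Chen \cite{chen} and Ivaki \cite{ivaki}.

The cubic form estimate is special to the affine power, and less is known about noncompact ancient solutions for other powers. In the isotropic case, such solutions were shown to translate when $n=\alpha=1$ by Bourni-Langford-Tinaglia \cite{blt20}, and when $n=1$ and $\frac12<\alpha<1$ by Bourni et al.\ \cite{bcnsww}. Choi-Choi-Daskalopoulos \cite{ccd24} proved the same for $\alpha=1$ in all dimensions, assuming that the solution lies in a cylinder with bounded cross-section. We know of no published classification for a power $\alpha\le\frac12$ other than $\frac1{n+2}$.

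Here we settle the noncompact case for every power, dimension and anisotropy. Solutions are defined by exhaustion, as in \cite{lt}, so they may have corners and flat sides, and nothing is assumed about them at infinity.

\begin{thm}\label{main}
For all $n\ge1$, $\alpha>0$ and $\psi$, a noncompact convex ancient solution of (\ref{flow}) either encloses a line and is stationary, or is a translating soliton.
\end{thm}

The proof starts from the differential Harnack estimate of Chow \cite{chow91} and Andrews \cite{andrews94}, which makes the support function $s$ of an ancient solution concave in time. The speed $w=-\pt s$ therefore increases from a limit $v_-$ at $t=-\infty$ to a limit $v_+$ at $t=+\infty$. By estimating how far the tip moves while a large cap is consumed, we show that the interior of the Gauss image is a hemisphere, and that $v_\pm$ are the speeds of two translations in the same direction. It remains to rule out a solution which accelerates from one to the other.

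For $\alpha>\frac12$, a conserved volume does this at once. For $\alpha\le\frac12$ that volume is infinite, and this is the main difficulty. We overcome it with a weak Harnack inequality for the linearized Monge-Amp\`ere operator. The Harnack inequalities of Caffarelli-Guti\'errez \cite{cg} and Maldonado \cite{maldonado} require a doubling condition, and the measure arising here is not doubling on convex sets once $\alpha\ge\frac1{n+1}$. We use only its behavior under dilations about one point, and obtain the necessary Poincar\'e inequality from the theorem of Brascamp and Lieb \cite{bl}.

A translating soliton of speed $v$ corresponds to an entire convex solution of
\begin{equation}\label{soliton}
\det \sigma_{ij}=v^{-\frac1\alpha}\rho(y),\qquad y\in\R^n,
\end{equation}
where the density $\rho$ is given in (\ref{s-flow}) below. So Theorem \ref{main} turns each classification of solutions of (\ref{soliton}) into a classification of noncompact ancient solutions. For the affine normal flow $\rho=1$, and the theorem of J\"orgens \cite{jorgens}, Calabi \cite{calabi} and Pogorelov \cite{pogorelov} returns the paraboloids of Loftin-Tsui. For isotropic flows with $\alpha>\frac12$, Urbas \cite{urbas} showed that the solitons are parametrized by bounded convex domains in $\R^n$. For $n=2$ and $\alpha<\frac14$, they were classified by Choi-Choi-Kim \cite{cck}. Jian-Wang \cite{jw} found many entire examples for $\alpha<\frac12$. We do not pursue the elliptic classification, and our proof does not depend on it.

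Loftin and Tsui left open whether the affine normal flow of a noncompact hypersurface is unique. For this reason their theorem concerns only the solutions obtained by exhaustion. We remove this restriction as well.

\begin{thm}\label{unique}
A complete noncompact convex classical solution of (\ref{flow}) which encloses no line agrees with the flow defined by exhaustion. In particular, it is determined by its initial hypersurface.
\end{thm}

Uniqueness for isotropic flows in a cylinder with bounded cross-section is in \cite{ccd22}. Smooth solutions with complete, locally uniformly convex initial data were constructed by Choi-Daskalopoulos-Kim-Lee \cite{cdkl} and, for a class of anisotropies, by Pan-Wei \cite{pw}.

The compact half of the theorem of Loftin-Tsui has no such extension. Compact ancient solutions which are not solitons are known in many cases \cite{bcnsww,ccd24,ccn,cs}, and Wang-Zhu \cite{wz} have recently classified them for $\alpha=1$. We check in Section \ref{compact-sec} that they exist for every isotropic flow other than the affine one. Theorem \ref{main} also has no analogue for the mean curvature flow, where Bourni-Langford-Tinaglia \cite{blt22} found convex eternal solutions which do not translate.

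Sections \ref{support-sec} and \ref{flow-sec} introduce the support function and the flow, and Section \ref{unique-sec} shows that classical solutions and solitons fit the definition. In Section \ref{chow-sec} we pass the differential Harnack estimate to the limit. Section \ref{speed-sec} bounds the speed on both sides, which gives smoothness in Section \ref{reg-sec}. The weak Harnack inequality is proved in Section \ref{weak-sec} and applied in Section \ref{apply-sec}. After the discussion of compact solutions, Section \ref{final-sec} gives precise statements of the theorems and completes their proofs.

Notation: Subscripts $i,j$ denote ordinary space derivatives, $\sigma^{ij}$ is the inverse of the Hessian $\sigma_{ij}$, and repeated indices are summed. The Lebesgue measure of a set $A$ is $|A|$, and $rA$ is its dilate about the origin. The Legendre transform of $\sigma$ is $\sigma^*$, and $\partial\sigma$ is the subdifferential. Positive constants $c$ and $C$ may change from line to line.

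\section{The support function}\label{support-sec}

A \emph{convex domain} is a nonempty open convex set $\cK\subset\R^{n+1}$. We call it \emph{regular} if it is bounded and its boundary is smooth with $K>0$. The support function and the recession cone of $\cK$ are
$$s(Y)=\sup_{p\in\cK}\langle p,Y\rangle,\qquad \cC=\{e:\cK+e\subset\cK\}.$$
Let $\cD$ be the interior of $\{s<\infty\}$. If $\cK$ is unbounded and contains no line, then $\cC\ne\{0\}$ and
$$\cD=\{Y:\langle e,Y\rangle<0\mbox{ for all nonzero }e\in\cC\}\neq\emptyset .$$
Thus for $Y\notin\cD$ there is a unit vector $e\in\cC$ with $\langle e,Y\rangle\ge0$, and equality holds if $Y\in\partial\cD$. For $Y\in\cD$, the sets $\cK\cap\{\langle\cdot,Y\rangle\ge a\}$ are bounded. See \cite{rockafellar} for these and the other facts of convex analysis used below.

Given orthonormal coordinates, write $Y=(y,-1)$ and $s(y)=s(y,-1)$, and let
$$D=\{y\in\R^n:(y,-1)\in\cD\}.$$
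Where the boundary is smooth and $K>0$, we have $K^{-1}=(1+|y|^2)^{\frac{n+2}2}\det s_{ij}$ by \cite[Section 7]{lt}. So (\ref{flow}) becomes
\begin{equation}\label{s-flow}
(-\pt s)^{\frac1\alpha}\det s_{ij}=\rho(y):=\psi\Big(\frac Y{|Y|}\Big)^{\frac1\alpha}(1+|y|^2)^{\frac\gamma2},
\qquad \gamma=\frac1\alpha-n-2 .
\end{equation}
Put $\mu=\rho\,dy$. We have
\begin{equation}\label{rho-size}
C^{-1}(1+|y|)^\gamma\le\rho(y)\le C(1+|y|)^\gamma .
\end{equation}
Since $y\cdot\nabla\log\rho$ is bounded, there is also an $N>0$ such that
\begin{equation}\label{dilate}
\mu(rA)\le r^N\mu(A)\qquad\mbox{for all Borel sets $A$ and all }r\ge1 .
\end{equation}

\section{The flow}\label{flow-sec}

For every $\alpha$ and $\psi$, a regular domain $\cJ$ evolves under (\ref{flow}) through regular domains $\cJ(t)$ until it shrinks to a point \cite{andrews00}. From then on we set $\cJ(t)=\emptyset$. This evolution preserves inclusions and commutes with translations, and $\lambda\cJ$ evolves as $\lambda\cJ(\lambda^{-1-n\alpha}t)$. Following \cite{lt}, we define the flow of any convex domain by
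$$\Psi_t\cK=\bigcup\,\{\cJ(t):\cJ\subset\cK\mbox{ regular}\}.$$
For bounded $\cK$ this is the viscosity solution of \cite{andrews00}.

By scaling, it is enough to take the union over $\cJ\Subset\cK$. By comparing small translates, $\cJ\Subset\cJ'$ implies $\cJ(t)\Subset\cJ'(t)$. Hence, if regular domains $\cJ^k\Subset\cJ^{k+1}$ exhaust $\cK$, then the $\cJ^k(t)$ exhaust $\Psi_t\cK$ in the same sense, and their support functions increase to that of $\Psi_t\cK$. It follows that $\Psi_t\cK$ is open and convex, and that $\Psi_t\Psi_\tau=\Psi_{t+\tau}$.

We need only one barrier.

\begin{lem}\label{barrier}
Given $r,T>0$, there is an $L>0$ with the following property. If $e$ is a unit vector and $\cK\supset B_r(p)+[-L,L]e$, then $p\in\Psi_T\cK$.
\end{lem}

\begin{proof}
Take $p=0$ and put $\delta=r/(2T)$. Let $\cE$ be a centered ellipsoid of revolution with axis $e$ and equatorial radius $r/2$. Make it so long that $(\max\psi)K_\cE^\alpha<\delta$ at the normals perpendicular to $e$. By compactness, for large $b$ we have
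$$(\max\psi)\,K_\cE^\alpha(Y)<g(Y):=\sqrt{\delta^2|Y|^2+b^2\langle e,Y\rangle^2}\qquad\mbox{on }\sph^n .$$
Here $g$ is the support function of an ellipsoid $\cE'$. The regular domains $\cE+(T-t)\cE'$ move inward with speed $g$, and at each normal their Gauss curvature is at most $K_\cE$. The maximum principle gives $\cE\subset\Psi_T(\cE+T\cE')$. Finally, $\cE+T\cE'\subset B_r+[-L,L]e$ for an $L$ independent of $e$.
\end{proof}

\begin{pro}\label{basic}
Let $\cK$ be an unbounded convex domain and let $t>0$.
\begin{enumerate}
\item For $p\in\cK$ and nonzero $e\in\cC$, the ray $p+[0,\infty)e$ meets $\Psi_t\cK$. In particular $\Psi_t\cK\ne\emptyset$. Its recession cone is $\cC$.
\item If $\cK$ contains a line, then $\Psi_t\cK=\cK$.
\item Otherwise, the support functions of $\cK$ and $\Psi_t\cK$ agree outside $\cD$.
\end{enumerate}
\end{pro}

\begin{proof}
A tube around the ray lies in $\cK$, so Lemma \ref{barrier} applies. The recession cone cannot grow because $\Psi_t\cK\subset\cK$, and it cannot shrink because $\Psi_t$ is monotone and commutes with translations. If $\cK$ contains a line, the lemma applies at every $p\in\cK$. For the last part, let $Y\notin\cD$ and choose a unit $e\in\cC$ with $\langle e,Y\rangle\ge0$. By the first part, for each $p\in\cK$ there is a $p'\in\Psi_t\cK$ with $\langle p',Y\rangle\ge\langle p,Y\rangle$.
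\end{proof}

\begin{dfn}\label{ancient-def}
An \emph{ancient solution} is a family of convex domains $\cK(t)$, $-\infty<t<T$, such that $\cK(t)=\Psi_{t-\tau}\cK(\tau)$ whenever $\tau<t<T$.
\end{dfn}

If one member of an ancient solution is unbounded, then by Proposition \ref{basic} all members have the same recession cone, and $\Psi_t$ continues the solution to all $t\in\R$.

\section{Classical solutions and solitons}\label{unique-sec}

The next criterion identifies a given family with the flow $\Psi_t$. The point is that, near $\partial\cD$, the support function loses only a small fraction of its value.

\begin{pro}\label{criterion}
Let $\cK(t)$, $0\le t<T$, be convex domains with support functions $s(\cdot,t)$, where $\cK(0)$ is unbounded and contains no line. Assume:
\begin{enumerate}
\item[(i)] $\Psi_t\cK(0)\subset\cK(t)\subset\cK(0)$.
\item[(ii)] $s$ is continuous on $\cD\times[0,T)$.
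\item[(iii)] Let $Y_0\in\cD\cap\sph^n$ and $t_0>0$, and let $\sigma$ be the support function of a smooth family of regular domains, with Gauss curvature $K_\sigma$. If $\sigma\ge s$ for $Y$ near $Y_0$ and $t\le t_0$, with equality at $(Y_0,t_0)$, then $-\pt\sigma\ge\psi K_\sigma^\alpha$ at that point.
\end{enumerate}
Then $\cK(t)=\Psi_t\cK(0)$.
\end{pro}

\begin{proof}
Let $\hat s$ be the support function of $\Psi_t\cK(0)$. Outside $\cD$ we have $s=\hat s$, by (i) and Proposition \ref{basic}. Fix $t_1\in(0,T)$ and place the origin so that $B_r\subset\Psi_{t_1}\cK(0)$ for some $r>0$. Take $\lambda>1$ such that $\Lambda=\lambda^{2+n\alpha}$ satisfies $\Lambda t_1<T$, and take $\epsilon>0$ with $\lambda(1-\epsilon)>1$.

For $p\in\cK(0)$ and a unit vector $e\in\cC$, the tube $B_{\epsilon r}((1-\epsilon)p)+[0,\infty)e$ lies in $\cK(0)$. Lemma \ref{barrier} gives $(1-\epsilon)p+Le\in\Psi_{t_1}\cK(0)$, with $L$ independent of $p$ and $e$. Therefore, on $\cD\cap\sph^n$,
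$$\hat s(Y,t_1)\ge(1-\epsilon)s(Y,0)-L\delta(Y),\qquad \delta(Y)=\min_{e\in\cC,\,|e|=1}\langle -e,Y\rangle .$$
Since $s(Y,0)\ge r$, there is a $\delta_0>0$ such that $\lambda\hat s(Y,t_1)>s(Y,0)$ whenever $0<\delta(Y)\le\delta_0$.

The set $A=\{Y\in\sph^n:\delta(Y)\ge\delta_0\}$ is compact in $\cD$. By Dini's theorem there is a regular $\cJ\Subset\cK(0)$ whose evolving support function satisfies
$$\lambda s_\cJ(\cdot,0)>s(\cdot,0)\mbox{ on }A,\qquad \lambda s_\cJ(\cdot,t_1)>s(\cdot,0)\mbox{ on }\partial A .$$
Then $\sigma(Y,t)=\lambda s_\cJ(Y,t/\Lambda)$ exceeds $s$ on the parabolic boundary of $A\times[0,\Lambda t_1]$. As $-\pt\sigma=\lambda^{-1}\psi K_\sigma^\alpha$, condition (iii) rules out a first point of contact. Thus $s(\cdot,\Lambda t_1)\le\lambda\hat s(\cdot,t_1)$ on $A$, and hence on all of $\cD$. Now let $\lambda\to1$.
\end{proof}

By a \emph{classical solution} on an open interval $I$ we mean a $C^2$ solution $F\colon M\times I\to\R^{n+1}$ of (\ref{flow}) such that each $F(\cdot,t)$ embeds $M$ onto the boundary of a convex domain $\cK(t)$. We do not require $K>0$.

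\begin{pro}\label{classical}
If the domains of a classical solution are unbounded and contain no line, then $\cK(t)=\Psi_{t-\tau}\cK(\tau)$ for all $\tau<t$ in $I$.
\end{pro}

\begin{proof}
We first note that the domains vary continuously. Since $\overline{\cK(t_0)}$ is the convex hull of its boundary, a compact subset of $\cK(t_0)$ lies in the interior of the convex hull of finitely many points $F(z,t_0)$. So it lies in $\cK(t)$ for $t$ near $t_0$. Likewise, a compact set which misses $\overline{\cK(t_0)}$ is cut off by finitely many tangent planes, and so it misses $\overline{\cK(t)}$ for $t$ near $t_0$.

We may therefore argue at a first point of contact with a compact barrier. A regular domain compactly contained in $\cK(\tau)$, and moving with $1+\epsilon$ times the speed (\ref{flow}), never touches $\partial\cK(t)$. Neither does a closed ball outside $\overline{\cK(\tau)}$ whose radius decreases at rate $\epsilon$. Letting $\epsilon\to0$ gives (i), with initial time $\tau$. Condition (ii) follows from the continuity of the domains, because for $Y\in\cD$ the points where $s(Y,t)$ is attained stay locally in a bounded cap of $\overline{\cK(\tau)}$.

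In the situation of (iii), let $s(Y_0,t_0)$ be attained at $F(z,t_0)$. Near this point $\cK(t_0)$ touches the regular domain from the inside, so $K\ge K_\sigma$. Moreover $\sigma(Y_0,t)\ge\langle F(z,t),Y_0\rangle$ for $t\le t_0$, with equality at $t_0$. Hence $-\pt\sigma\ge\psi K^\alpha\ge\psi K_\sigma^\alpha$, and Proposition \ref{criterion} applies.
\end{proof}

A translating soliton may have flat vertical sides and need not be classical, so we treat solitons separately.

\begin{pro}\label{translator}
Let $v>0$, and let $\sigma$ be a smooth convex solution of (\ref{soliton}) on $\R^n$. Then the interiors $\cK(t)$ of the sets $\{(x,x^{n+1}):x^{n+1}\ge\sigma^*(x)+vt\}$ form an ancient solution.
\end{pro}

\begin{proof}
Here $\cD$ is the open lower half-space and $s(y,t)=\sigma(y)-vt$ solves (\ref{s-flow}), which gives (ii) and (iii). Let $\cJ\Subset\cK(0)$ be regular. The function $s-s_\cJ$ is lower semicontinuous in $(Y,t)$ for $Y\in\sph^n$. It is positive at $t=0$, and it stays positive outside $\cD$, where $s$ does not depend on $t$. By the maximum principle it stays nonnegative in $\cD$. This gives (i). Any other initial time is handled by a translation.
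\end{proof}

\section{The Differential Harnack Estimate}\label{chow-sec}

From here through Section \ref{apply-sec}, $\cK(t)$, $t\in\R$, is an ancient solution which is unbounded and contains no line. Its support function is not yet known to be differentiable, so we work with the mean speeds
$$w[t_1,t_2]=\frac{s(\cdot,t_1)-s(\cdot,t_2)}{t_2-t_1}\ge0,\qquad t_1<t_2,$$
on $\cD$, and with the Monge-Amp\`ere measures $m_t(A)=|\partial s(\cdot,t)(A)|$ on $D$.

The estimate of Chow \cite{chow91} and Andrews \cite{andrews94,andrews00} concerns a regular solution which starts at time $\tau$. It says that $(t-\tau)^\beta(-\pt s)$ is nondecreasing in $t$ at each fixed normal, where $\beta=\frac{n\alpha}{1+n\alpha}$. So for such a solution and $\tau<t_1<t<t_2$,
\begin{equation}\label{chow}
\Big(\frac{t_1-\tau}{t-\tau}\Big)^\beta w[t_1,t]\le-\pt s(\cdot,t)\le\Big(\frac{t_2-\tau}{t-\tau}\Big)^\beta w[t,t_2].
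\end{equation}
This way of turning displacement into speed is used in \cite{andrews00,ccd22}. For the resulting concavity of weak ancient solutions, compare \cite[Lemma 2.3]{wz}.

\begin{pro}\label{concave}
The function $s$ is continuous on $\cD\times\R$ and concave in $t$. It is the locally uniform limit there of the support functions $s^k$ of regular solutions, and for each $a>0$,
\begin{equation}\label{approx-speed}
w[t-a,t]-o(1)\le-\pt s^k(\cdot,t)\le w[t,t+a]+o(1)
\end{equation}
locally uniformly as $k\to\infty$. As measures on $D$,
\begin{equation}\label{measures}
w[t-a,t]^{\frac1\alpha}\,m_t\le\mu\le w[t,t+a]^{\frac1\alpha}\,m_t .
\end{equation}
\end{pro}

\begin{proof}
Apply (\ref{chow}) to an exhaustion of $\cK(\tau)$, pass to the limit, and let $\tau\to-\infty$. We get $w[t_1,t]\le w[t,t_2]$, which is concavity. Being finite, convex in $Y$, and monotone and concave in $t$, the function $s$ is continuous. By Dini's theorem the exhaustions converge locally uniformly. So we may take for $s^k$ the flow of a sufficiently large regular subdomain of $\cK(-k)$, and (\ref{approx-speed}) follows from (\ref{chow}). Each $s^k$ solves (\ref{s-flow}), and the weak continuity of Monge-Amp\`ere measures gives (\ref{measures}).
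\end{proof}

By concavity, the limits
$$v_\pm(Y)=\lim_{t\to\pm\infty}\frac{-s(Y,t)}t,\qquad Y\in\cD,$$
exist, and $0\le v_-\le w[t_1,t_2]\le v_+\le\infty$. Both limits are homogeneous of degree one. Because of the sign of $t$, the function $v_-$ is convex and $v_+$ is concave.

\section{Bounds on the speed}\label{speed-sec}

This section is devoted to the following proposition.

\begin{pro}\label{speed}
The cone $\cD$ is a half-space. In coordinates in which it is the lower half-space, $v_-$ and $v_+$ are constant on $D=\R^n$, and $0<v_-\le v_+<\infty$.
\end{pro}

Fix any unit vector $e\in\cC$, and take coordinates with $e=e_{n+1}$. Translate the variable $y$ so that $0\in D$; this preserves (\ref{rho-size}). Subtract an affine function of $y$ from $s$ so that $s(y,0)\ge s(0,0)=0$. Let $u(\cdot,t)=s(\cdot,t)^*$. Then also $u(x,0)\ge u(0,0)=0$. The interior $\Omega$ of $\{u(\cdot,t)<\infty\}$ is a fixed translate of the projection of $\cK(t)$ along $e$. By Proposition \ref{basic} it does not depend on $t$.

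For $h\ge1$, define
$$S_h=\{x\in\Omega:u(x,0)<h\},\qquad Q_h=S_h-S_h,$$
$$\|y\|_h=\frac1h\sup_{x\in Q_h}x\cdot y,\qquad P_h=\{y:\|y\|_h<1\}.$$
The set $S_h$ is open and convex, $rS_h\subset S_h$ for $0<r\le1$, and $S_h\subset\overline{Q_h}$. The natural speed and time scale of the cap of height $h$ are
$$\theta_h=\Big(\frac{\mu(P_h)}{|Q_h|}\Big)^\alpha,\qquad\tau_h=\frac h{\theta_h}.$$
Constants in this section may depend on the solution and on the choices above, but not on $h$.

Since $0\in D$, we have $u(x,0)\ge c|x|-C$. So $S_h\subset B_{Ch}$, and $P_h\supset B_{c_0}$ for some $c_0>0$. As $n+\gamma=\frac1\alpha-2$, we may fix an exponent $d$ with
$$\max(n+\gamma,0)<d<\frac1\alpha .$$
Then
\begin{equation}\label{growth}
\mu(rP)\le Cr^d\mu(P)\qquad\mbox{for all Borel sets $P\supset B_{c_0}$ and all }r\ge1 .
\end{equation}
Indeed, (\ref{rho-size}) gives $\rho(ry)\le Cr^\gamma\rho(y)$ for $|y|\ge c_0$, and it also gives $\mu(B_{c_0r})\le Cr^d\mu(B_{c_0})$.

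We first bound the displacement in time $\tau_h$ from above.

\begin{lem}\label{upper}
For each $\epsilon\in(0,1]$ there is an $L$ such that
$$s(y,\tau_h)\ge-h\,(\epsilon\|y\|_h+L)\qquad\mbox{for all $y\in\R^n$ and }h\ge1 .$$
\end{lem}

\begin{proof}
If $x_h$ is the centroid of $S_h$, then $x_h+\frac1{n+1}Q_h\subset S_h$. Put $\epsilon'=\frac\epsilon{2n+2}$ and $G=\epsilon x_h+\epsilon'Q_h$, so that $G+\epsilon'Q_h\subset\epsilon S_h$. It suffices to find an $x\in G$ with $u(x,\tau_h)\le Lh$, since then $s(y,\tau_h)\ge x\cdot y-Lh$ and $x\in\epsilon\overline{Q_h}$.

Suppose instead that $u(\cdot,\tau_h)>Lh$ on $G$, where $L\ge2$. For $x\in G\subset\Omega$, let $y$ be a subgradient of $u(\cdot,\tau_h)$ at $x$. Then
$$s(y,\tau_h)<x\cdot y-Lh,\qquad s(y,0)\ge x\cdot y+\epsilon'h\|y\|_h-h,$$
the second because $x+\epsilon'Q_h\subset S_h$. So the support function has changed at $y$, and Proposition \ref{basic} forces $y\in D$. Moreover $y$ belongs to
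$$Z=\big\{y\in D:w[0,\tau_h](y)\ge\theta_h(L-1+\epsilon'\|y\|_h)\big\}.$$
Thus $G\subset\partial s(\cdot,\tau_h)(Z)$. By the first inequality in (\ref{measures}) and by (\ref{growth}),
\begin{align*}
(\epsilon')^n|Q_h|\le m_{\tau_h}(Z)
&\le\theta_h^{-\frac1\alpha}\int_{\R^n}(L-1+\epsilon'\|y\|_h)^{-\frac1\alpha}\,d\mu\\
&\le C_\epsilon\,\theta_h^{-\frac1\alpha}\sum_{k\ge0}(2^kL)^{-\frac1\alpha}\mu(2^kLP_h)
\le C_\epsilon L^{d-\frac1\alpha}|Q_h| .
\end{align*}
This is false for large $L$.
\end{proof}

Let $\theta=\liminf_{h\to\infty}\theta_h$. If $\theta<\infty$, then $\tau_h\to\infty$ along a sequence on which $\theta_h\to\theta$. Dividing the inequality of Lemma \ref{upper} by $\tau_h$ gives
\begin{equation}\label{v-plus}
v_+(y)\le\theta\Big(\frac\epsilon{c_0}|y|+L\Big),\qquad y\in D .
\end{equation}
It follows that $\theta>0$. Otherwise all mean speeds would vanish, contrary to the second inequality in (\ref{measures}).

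\begin{lem}\label{shrink}
There is a $c>0$ such that, for each fixed $r\in(0,1)$, we have $\mu(rP_h)\ge cr^d\mu(P_h)$ for all large $h$.
\end{lem}

\begin{proof}
If $\Omega$ is bounded, then $rP_h\supset B_{c_0}$ for large $h$, and we apply (\ref{growth}) to $rP_h$. If $\Omega$ is unbounded, then $|Q_h|\to\infty$, and $\theta>0$ implies $\mu(P_h)\to\infty$. So for large $h$, at least half of $\mu(P_h)$ lies in $\{|y|\ge1/r\}$. There $\rho(ry)\ge cr^\gamma\rho(y)$, and hence $\mu(rP_h)\ge cr^{n+\gamma}\mu(P_h)$.
\end{proof}

Next we show that the tip has moved by a definite fraction of $h$ in a past time interval of length $\tau_h$.

\begin{lem}\label{lower}
We have $\theta<\infty$ and $v_-(0)>0$.
\end{lem}

\begin{proof}
Let $y\in P_h$. For $x\in S_h$ we have $x\cdot y\le h$. If $x\in\Omega\setminus S_h$, then $rx\in S_h$ for $0<r<h/u(x,0)$, and so $x\cdot y\le u(x,0)$. Hence $0\le s(y,0)\le h$, and in particular $P_h\subset D$. By Lemma \ref{upper}, $s(y,\tau_h)\ge-Ch$. Concavity and monotonicity in time now give
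$$0\le s\le Ch\qquad\mbox{on }P_h\times[-2\tau_h,0].$$
At these times, therefore, the subgradients of $s$ on $\frac12P_h$ lie in $C\overline{Q_h}$. So for $r\le\frac12$,
$$m_t(rP_h)\le C|Q_h|,\qquad|s(y,t)-s(0,t)|\le Crh\quad\mbox{for }y\in rP_h .$$

Put $q_h=w[-2\tau_h,-\tau_h](0)$. Then $w[-2\tau_h,-\tau_h]\le q_h+Cr\theta_h$ on $rP_h$. Lemma \ref{shrink} and the second inequality in (\ref{measures}) show that, for large $h$,
$$cr^d\mu(P_h)\le\mu(rP_h)\le C(q_h+Cr\theta_h)^{\frac1\alpha}|Q_h| .$$
That is, $q_h\ge(cr^{\alpha d}-Cr)\theta_h$, with $c$ and $C$ independent of $r$. Since $\alpha d<1$, a small fixed $r$ gives $q_h\ge c\theta_h$ for all large $h$.

By concavity $q_h\le w[0,1](0)$, so $\theta_h$ is bounded for large $h$. Then $\tau_h\to\infty$, and $v_-(0)=\lim q_h\ge c\theta>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{speed}]
Return to the homogeneous variable $Y$. Since $v_-$ is convex, homogeneous and somewhere positive, there is a linear function $\ell$ with $\ell\le v_-$ on $\cD$ and $\ell>0$ at some point of $\cD$. By (\ref{v-plus}) and Lemma \ref{lower}, for every unit vector $e\in\cC$ and every $\epsilon>0$,
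$$\ell(Y)\le v_+(Y)\le\epsilon|Y|+C_{e,\epsilon}\,|\langle e,Y\rangle|\qquad\mbox{on }\cD .$$
The inequality between the outer terms extends to $\partial\cD$. Each $Y\in\partial\cD$ is perpendicular to some such $e$, so $\ell\le0$ on $\partial\cD$. The half-space $\{\ell>0\}$ thus meets $\cD$ and misses $\partial\cD$, and so it lies in $\cD$. As $\cD$ is itself contained in a half-space, the two are equal.

Now $D=\R^n$. The function $v_+$ is finite, concave and nonnegative on $\R^n$, so it is constant. The function $v_-$ is convex and bounded above, so it is constant too.
\end{proof}

\section{Regularity of the support function}\label{reg-sec}

We keep the coordinates of Proposition \ref{speed}. The following Pogorelov-type estimate is due to Guti\'errez-Huang \cite{gh} for $\alpha=1$ and constant $\rho$. The general case is contained in \cite[Proposition 11.1]{lt}.

\begin{pro}\label{pogorelov}
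Let $\sigma$ be a smooth solution of (\ref{s-flow}) on $\overline{B_R}\times[T_0,T]$ which is convex in $y$ and exceeds a constant $H$ on the parabolic boundary. On $\{\sigma<H\}$, the quantity $(H-\sigma)|\nabla^2\sigma|$ is bounded in terms of $n$, $\alpha$, $\rho$, $R$ and $\sup(|H-\sigma|+|\nabla\sigma|)$.
\end{pro}

\begin{pro}\label{smooth}
The function $s$ is a smooth solution of (\ref{s-flow}) on $\R^n\times\R$, with $s_{ij}>0$. The speed $w=-\pt s$ satisfies
\begin{equation}\label{w-eq}
v_-\le w\le v_+,\qquad\lim_{t\to\pm\infty}w(y,t)=v_\pm,\qquad \alpha w\,s^{ij}w_{ij}=\pt w\ge0 .
\end{equation}
\end{pro}

\begin{proof}
Let $E\subset\R^n\times(-\infty,T)$ be compact. Since $\cK(T)$ is open, we may subtract a linear function so that $s(y,T)\to\infty$ as $|y|\to\infty$. Take $H>\max_Es+1$. We have $s(y,t)\ge s(y,T)+v_-(T-t)$ for $t\le T$. So $s>H+1$ on the parabolic boundary of a large cylinder $\overline{B_R}\times[T_0,T]\supset E$.

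The approximations $s^k$ of Proposition \ref{concave} are locally uniformly bounded, and by convexity so are their gradients. Proposition \ref{pogorelov} bounds $\nabla^2s^k$ on $E$ for large $k$. By (\ref{approx-speed}) we also have $v_-/2\le-\pt s^k\le2v_+$ on $E$, which bounds $\det s^k_{ij}$ from below. The equation $\pt s^k=-(\rho/\det s^k_{ij})^\alpha$ is thus locally uniformly parabolic, and it is concave in the Hessian. The estimates of Krylov \cite{krylov} and Schauder show that $s^k\to s$ locally in $C^\infty$. The first two assertions in (\ref{w-eq}) and the sign of $\pt w$ follow from concavity in time. The equation for $w$ is the time derivative of (\ref{s-flow}).
\end{proof}

\begin{rem}
The domain $\Omega=\nabla s(\cdot,t)(\R^n)$ does not depend on $t$, and its volume is $\int w^{-1/\alpha}d\mu$. If $\alpha>\frac12$ this integral is finite, and $\pt w\ge0$ already forces $w$ to be constant. If $\alpha\le\frac12$ it is infinite. The next two sections, which apply to every $\alpha$, localize this argument.
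\end{rem}

\section{A Weak Harnack Inequality}\label{weak-sec}

In this section $\sigma$ is any smooth function on $\R^n$ with $\sigma_{ij}>0$ whose Monge-Amp\`ere measure $m=\det\sigma_{ij}\,dy$ satisfies
$$\Lambda^{-1}\mu\le m\le\Lambda\mu .$$
The only property of $\mu$ we use is (\ref{dilate}). Let $u=\sigma^*$ on the open convex set $\Omega=\nabla\sigma(\R^n)$, and let
$$S_h=\{x\in\Omega:u(x)<\min u+h\},\qquad h>0 .$$
We regard a function of $y$ also as a function of $x=\nabla\sigma(y)$. Under this change of variables $dm=dx$, and
$$|df|^2:=\sigma^{ij}\frac{\partial f}{\partial y^i}\frac{\partial f}{\partial y^j}=u^{ij}\frac{\partial f}{\partial x^i}\frac{\partial f}{\partial x^j}.$$

\begin{pro}\label{weak-harnack}
Let $\lambda\ge0$, and let $f(y)$ be smooth and positive with $\sigma^{ij}f_{ij}\le\lambda f$ on $\R^n$. Given $\epsilon\in(0,1)$, there is a $C=C(n,N,\Lambda,\epsilon)$ such that, for every $h>0$,
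$$f\le f|_{y=0}\;e^{C(1+\sqrt{\lambda h})}$$
on $S_h$, outside a set of measure at most $\epsilon|S_h|$.
\end{pro}

The square root in the exponent will be essential. The proof combines a measure estimate of Caffarelli-Guti\'errez type \cite{cg}, obtained by sliding as in \cite{savin,le}, with Moser's estimate for $\log f$ \cite{moser} and a Poincar\'e inequality. Maldonado \cite{maldonado} combines such tools under the doubling condition. Our Poincar\'e inequality is that of Brascamp-Lieb \cite{bl}; see \cite{bobkov} for convex domains. It says that if $G\subset\R^n$ is bounded, open and convex, and $V$ and $g$ are smooth near $\overline G$ with $V_{ij}>0$, then
\begin{equation}\label{BL}
\min_{a\in\R}\int_G(g-a)^2e^{-V}dx\le\int_GV^{ij}g_ig_j\,e^{-V}dx .
\end{equation}

Subtracting an affine function from $\sigma$ only translates the sets $S_h$. So we assume $\sigma(0)=0$, $\nabla\sigma(0)=0$ and $f(0)=1$. Then $u\ge u(0)=0$, and the sets $S_h$ and $\Sigma_h=\{\sigma<h\}$ are bounded convex neighborhoods of the origin. For $b\ge1$ we have $S_{bh}\subset bS_h$ and $\Sigma_{bh}\subset b\Sigma_h$.

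Let $0<\kappa<1$, $x\in\kappa S_h$ and $y=\nabla u(x)$. Then $h>u(x/\kappa)\ge(\kappa^{-1}-1)\,x\cdot y$, while $\sigma(y)\le x\cdot y$. The same holds with $u$ and $\sigma$ exchanged, so
\begin{equation}\label{sections}
\nabla u(\kappa S_h)\subset\Sigma_{\kappa h/(1-\kappa)},\qquad\nabla\sigma(\kappa\Sigma_h)\subset S_{\kappa h/(1-\kappa)} .
\end{equation}
With (\ref{dilate}), the case $\kappa=\frac12$ gives
\begin{equation}\label{volumes}
m(\Sigma_{bh})\le\Lambda^2(2b)^N\,m(\tfrac12\Sigma_h)\le\Lambda^2(2b)^N|S_h|,\qquad b\ge1 .
\end{equation}

\begin{lem}\label{abp}
There is a $c_1=c_1(n,N,\Lambda)>0$ such that $|\{x\in S_h:f<\frac32\}|\ge c_1|S_h|$ whenever $\lambda h\le1$.
\end{lem}

\begin{proof}
For $x\in\frac12S_h$ we have $2x\cdot y\le\sigma(y)+u(2x)<\sigma(y)+h$. So the function
$$y\mapsto hf(y)+\sigma(y)-x\cdot y$$
exceeds $hf+\frac12(\sigma-h)$, and it equals $h$ at $y=0$. It therefore attains its minimum, at a point of $A=\Sigma_{3h}\cap\{f<\frac32\}$. At that point $x=\nabla(\sigma+hf)$ and the matrix $\sigma_{ij}+hf_{ij}$ is nonnegative. By the arithmetic-geometric mean inequality,
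$$\det(\sigma_{ij}+hf_{ij})\le\Big(1+\frac{\lambda hf}n\Big)^n\det\sigma_{ij}\le e^{3/2}\det\sigma_{ij}$$
there. The area formula gives $m(A)\ge2c|S_h|$, where $2c=2^{-n}e^{-3/2}$.

By (\ref{dilate}) and (\ref{volumes}),
$$m(\Sigma_{3h}\setminus\kappa\Sigma_{3h})\le\Lambda(1-\kappa^N)\mu(\Sigma_{3h})\le C(1-\kappa^N)|S_h| .$$
Fix $\kappa\in(\frac12,1)$ so that this is at most $c|S_h|$, and put $b=3\kappa/(1-\kappa)$. By (\ref{sections}), $\nabla\sigma$ maps $A\cap\kappa\Sigma_{3h}$ into $S_{bh}$. The image has measure at least $c|S_h|\ge cb^{-n}|S_{bh}|$. Now replace $h$ by $h/b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak-harnack}]
Choose a new $\kappa\in(0,1)$ with $1-\kappa^n=\frac12\min(\epsilon,c_1)$, and put $G_h=\kappa S_h$. Let $\ell=\log f$, and let $\ell_h$ be the Lebesgue mean of $\ell$ over $G_h$.

We have $\sigma^{ij}\ell_{ij}+|d\ell|^2\le\lambda$. Put $H=h/(1-\kappa)$ and $\chi=(2H-\sigma)_+$. The cofactor matrix of $\sigma_{ij}$ is divergence free, so we may multiply by $\chi^2$ and integrate by parts against $m$. This gives
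$$\int\chi^2|d\ell|^2\,dm\le2\lambda\int\chi^2\,dm+4\int|d\chi|^2\,dm .$$
Another integration by parts shows that
$$\int|d\chi|^2\,dm=-\int\sigma^{ij}\sigma_i\chi_j\,dm=n\int\chi\,dm .$$
By (\ref{sections}), $\chi\ge H$ on $\nabla u(G_h)$. Using (\ref{volumes}), we obtain
$$\int_{G_h}|d\ell|^2\,dx\le8\Big(\lambda+\frac nH\Big)m(\Sigma_{2H})\le C\Big(\lambda+\frac1h\Big)|G_h| .$$
Apply (\ref{BL}) on $G_h$ with $V=u/h$, which lies between $0$ and $1$. The result is
\begin{equation}\label{bmo}
\frac1{|G_h|}\int_{G_h}(\ell-\ell_h)^2\,dx\le C(1+\lambda h).
\end{equation}

If $\lambda h\le1$, Lemma \ref{abp} shows that $\ell<\log\frac32$ on a fraction at least $c_1/2$ of $G_h$. Then (\ref{bmo}) gives $\ell_h\le C$. If $\lambda h>1$, then (\ref{bmo}) and $|G_h|\le2^n|G_{h/2}|$ give $|\ell_h-\ell_{h/2}|\le C\sqrt{\lambda h}$. Halving $h$ repeatedly and summing a geometric series, we find $\ell_h\le C(1+\sqrt{\lambda h})$ for all $h$.

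By (\ref{bmo}) and Chebyshev's inequality, $\ell\le C(1+\sqrt{\lambda h})$ on $G_h$ outside a set of measure $\frac\epsilon2|G_h|$. Finally, $|S_h\setminus G_h|\le\frac\epsilon2|S_h|$.
\end{proof}

\section{Applying the Weak Harnack Inequality}\label{apply-sec}

We now show that the two limiting speeds agree. The idea is to compare the times $T$ and $-T$ on a cap whose height is a large multiple of $T$. On most of this cap, the speed is close to $v_+$ at time $T$ and close to $v_-$ at time $-T$. But the cap has hardly moved in between, so the $\mu$-measure of its Gauss image cannot have grown much. These two facts are incompatible unless $v_-=v_+$.

\begin{pro}\label{equal}
We have $v_-=v_+$.
\end{pro}

\begin{proof}
Suppose that $\delta=v_+-v_->0$. Choose $\eta\in(0,1)$ so small that
\begin{equation}\label{eta}
(1+\eta)^N\Big[\big(v_-+\tfrac\delta4\big)^{\frac1\alpha}+\eta\,v_+^{\frac1\alpha}\Big]<(1-\eta)\big(v_+-\tfrac\delta4\big)^{\frac1\alpha}.
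\end{equation}
For large $T$, put $h=4\delta T/\eta$. Let $u^\pm$ be the Legendre transform of $s(\cdot,\pm T)$ minus its minimum value. Both are defined on $\Omega$, and we write $S^\pm_a=\{u^\pm<a\}$ and $w^\pm(x)=w(\nabla u^\pm(x),\pm T)$. By (\ref{s-flow}) and (\ref{w-eq}), Proposition \ref{weak-harnack} applies to every $s(\cdot,t)$ with the same $\Lambda$. We use it with $\epsilon=5^{-n}\eta$.

\emph{The speed at time $T$.} By (\ref{w-eq}), the positive function $f=v_+-w(\cdot,T)+1/T$ satisfies $s^{ij}f_{ij}\le0$, and $f(0)\to0$ as $T\to\infty$. So for large $T$,
\begin{equation}\label{plus}
\big|\{x\in S^+_{2h}:w^+<v_+-\tfrac\delta4\}\big|\le\epsilon|S^+_{2h}| .
\end{equation}

\emph{The speed at time $-T$.} The function $w-v_-$ is a subsolution at each fixed time, which is the wrong sign, so we average it in time. Let $R>1$ be a constant to be chosen, put $b=2R/T$, and define
$$f(y)=\delta e^{-R}+b\int_{-T}^{-T/2}e^{-b(t+T)}\big(w(y,t)-v_-\big)\,dt .$$
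Since $w$ increases in time and $w-v_-\le\delta$, we have $f\ge w(\cdot,-T)-v_-$.

Let $a^{ij}(y)=s^{ij}(y,-T)$ and $g(y,t)=n-a^{ij}s_{ij}(y,t)$. Then $g(\cdot,-T)=0$ and $\pt g=a^{ij}w_{ij}$. The arithmetic-geometric mean inequality and (\ref{s-flow}) give
$$g(y,t)\le n\Big[1-\Big(\frac{w(y,-T)}{w(y,t)}\Big)^{\frac1{n\alpha}}\Big]
\le\frac1\alpha\log\frac{w(y,t)}{v_-}\le\frac{w(y,t)-v_-}{\alpha v_-}.$$
Integrating by parts in time, we find
$$a^{ij}f_{ij}=b\,e^{-R}g(\cdot,-T/2)+b^2\int_{-T}^{-T/2}e^{-b(t+T)}g\,dt\le\lambda f,\qquad\lambda=\frac b{\alpha v_-}.$$

Now $2h\lambda=16\delta R/(\alpha\eta v_-)$ does not depend on $T$. For fixed $R$ and large $T$,
$$f(0)\le\delta e^{-R}+w(0,-T/2)-v_-\le2\delta e^{-R}.$$
So Proposition \ref{weak-harnack} bounds $f$ by $2\delta e^{-R+C\sqrt R}$ on $S^-_{2h}$, outside a fraction $\epsilon$ of that set. Here $C$ is independent of $R$ and $T$. Choose $R$ so that this bound is at most $\delta/4$. Then for large $T$,
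\begin{equation}\label{minus}
\big|\{x\in S^-_{2h}:w^->v_-+\tfrac\delta4\}\big|\le\epsilon|S^-_{2h}| .
\end{equation}

\emph{Comparison of the two times.} The difference $s(\cdot,-T)-s(\cdot,T)$ takes values in $[2v_-T,2v_+T]$. So does the difference $s(\cdot,T)^*-s(\cdot,-T)^*$, and so does the difference of the minima of these transforms. Hence $|u^+-u^-|\le2\delta T=\eta h/2$. Define
$$U=\{x\in\Omega:(1+\eta)u^-(x)<u^+(x)+\eta h\}.$$
Then $S^-_{h/2}\subset U\subset S^\pm_{2h}\subset S^-_{5h/2}$, and so $|S^\pm_{2h}|\le5^n|U|$. The exceptional sets in (\ref{plus}) and (\ref{minus}) thus have measure at most $\eta|U|$.

We claim that $\nabla u^+(U)\subset(1+\eta)\nabla u^-(U)$. Let $x\in U$ and $y=\nabla u^+(x)$. Since $\nabla u^-$ maps $\Omega$ onto $\R^n$, there is an $x'\in\Omega$ with $(1+\eta)\nabla u^-(x')=y$. By convexity,
\begin{align*}
(1+\eta)u^-(x')-x'\cdot y&\le(1+\eta)u^-(x)-x\cdot y\\
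&<u^+(x)-x\cdot y+\eta h\le u^+(x')-x'\cdot y+\eta h .
\end{align*}
So $x'\in U$, which proves the claim.

By (\ref{s-flow}), $\mu(\nabla u^\pm(U))=\int_U(w^\pm)^{1/\alpha}dx$. The claim and (\ref{dilate}) therefore give
$$\int_U(w^+)^{\frac1\alpha}\,dx\le(1+\eta)^N\int_U(w^-)^{\frac1\alpha}\,dx .$$
Together with (\ref{plus}) and (\ref{minus}), this contradicts (\ref{eta}).
\end{proof}

\section{Compact solutions}\label{compact-sec}

The next proposition shows that noncompactness cannot be dropped from Theorem \ref{main}. It is not used in the proof of that theorem. Both constructions are standard in kind, and much finer results are known in special cases \cite{bcnsww,ccd24,ccn,cs,wz}.

\begin{pro}\label{compact}
If $\psi=1$ and $\alpha\ne\frac1{n+2}$, there is a bounded ancient solution which does not shrink homothetically.
\end{pro}

\begin{proof}
First let $\alpha<\frac1{n+2}$. Divide $s|_{\sph^n}$ by the radius $r(t)$ of a shrinking sphere, and use the time $\tau=-\log r$. The flow becomes $\partial_\tau s=s-K^\alpha$. Its linearization at $s=1$ is $1+\alpha(\Delta+n)$, which has the positive eigenvalues $1+n\alpha$ and $1-(n+2)\alpha$ on the spherical harmonics of degrees $0$ and $2$. So, among even functions, the unstable manifold \cite[Chapter 9]{lunardi} has dimension at least two. Each of its points lies on an ancient solution which becomes round as $t\to-\infty$. Such a solution is homothetic only if it is a centered sphere, and these spheres fill only a curve.

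Now let $\alpha>\frac1{n+2}$. Regular solutions then become round as they shrink, by \cite{agn,bcd}, and by \cite{andrews98,andrews03} for $n=1$. Evolve the centered ellipsoid with semiaxes $1,\dots,1,k$, where $k\ge3$. After a dilation and a shift of time, we get a centrally symmetric solution $\cE^k(t)$ with inradius $1$ and circumradius $2$ at $t=0$. It starts at a time $-T_k<0$, when its circumradius is at least $k$.

Fix $T>0$, and take $L$ from Lemma \ref{barrier} with $r=\frac12$. If $p\in\cE^k(t)$ for some $t\in[-T,0]$, then $\cE^k(t)\supset B_{1/2}+[0,\frac12]p$. So either $|p|<4L$, or $p/4\in\cE^k(0)$ and $|p|\le8$. It follows that $T_k\to\infty$, and that the solutions are uniformly bounded on bounded time intervals. They contain $B_{1/2}$ up to a fixed time $t_0>0$, and (\ref{chow}) bounds their speeds locally on $(-\infty,t_0)$. Hence a subsequence converges to a family $\cK(t)$, $t<t_0$. For $\lambda>1$ and large $k$ we have $\lambda^{-1}\cE^k(\tau)\subset\cK(\tau)\subset\lambda\cE^k(\tau)$. Applying $\Psi_t$ and the scaling law shows that $\cK(t)$ is an ancient solution.

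The proof of (\ref{measures}) applies equally to this bounded solution. If it were homothetic, the surface area measure of $\cK(0)$ would therefore have density $c\,s^{-1/\alpha}$. By Caffarelli's regularity theory for the Minkowski problem \cite{caffarelli}, $\cK(0)$ would be regular, and hence a ball. But its inradius is $1$ and its circumradius is $2$.
\end{proof}

\section{Proofs of Theorems}\label{final-sec}

An ancient solution containing a line is stationary, by Proposition \ref{basic}. Theorem \ref{main} thus follows from the next statement, which includes its converse.

\begin{thm}\label{precise}
Let $n\ge1$ and $\alpha>0$, and let $\psi$ be smooth and positive. Let $\cK(t)$, $-\infty<t<T$, be unbounded convex domains containing no line. The following are equivalent.
\begin{enumerate}
\item $\cK(t)$ is an ancient solution in the sense of Definition \ref{ancient-def}.
\item There are orthonormal coordinates, a constant $v>0$ and a smooth convex solution $\sigma$ of (\ref{soliton}) on $\R^n$ such that $\cK(t)$ is the interior of
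$$\{(x,x^{n+1}):x^{n+1}\ge\sigma^*(x)+vt\}.$$
\end{enumerate}
Both hold if the hypersurfaces $\partial\cK(t)$ form a classical solution of (\ref{flow}).
\end{thm}

\begin{proof}
Assume the first statement. By Propositions \ref{speed}, \ref{smooth} and \ref{equal}, in suitable coordinates $\cC$ is the ray spanned by $e_{n+1}$, and $s$ is a smooth solution of (\ref{s-flow}) on $\R^n\times\R$ with constant speed $v>0$. So $s(y,t)=\sigma(y)-vt$, where $\sigma$ solves (\ref{soliton}), and $\overline{\cK(t)}$ is the epigraph of $\sigma^*+vt$. The converse is Proposition \ref{translator}, and the last assertion follows from Proposition \ref{classical}.
\end{proof}

Here is the precise form of Theorem \ref{unique}.

\begin{thm}
Let $\cK$ be a convex domain containing no line. If the domains $\cK(t)$, $0<t<T$, of a classical solution are unbounded and have union $\cK$, then $\cK(t)=\Psi_t\cK$.
\end{thm}

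\begin{proof}
By Proposition \ref{classical} the domains are nested, so each regular $\cJ\Subset\cK$ lies in $\cK(\tau)$ for small $\tau>0$. The same proposition and the continuity of the domains then give
$$\Psi_t\cK=\bigcup_{0<\tau<T-t}\Psi_t\cK(\tau)=\bigcup_{0<\tau<T-t}\cK(t+\tau)=\cK(t).$$
\end{proof}

Finally, we record exactly how far the theorem of Loftin-Tsui extends among the isotropic flows.

\begin{thm}
Let $\psi=1$, and consider ancient solutions containing no line, either classical or in the sense of Definition \ref{ancient-def}. The noncompact ones are translating solitons for every $\alpha>0$. The compact ones are all shrinking solitons if and only if $\alpha=\frac1{n+2}$. For that power, the solutions are elliptic paraboloids and ellipsoids.
\end{thm}

\begin{proof}
In view of Theorem \ref{precise} and Proposition \ref{compact}, only the last sentence needs proof. For $\alpha=\frac1{n+2}$ we have $\rho=1$, so $\sigma$ is a quadratic polynomial \cite{jorgens,calabi,pogorelov}, and the noncompact solutions are paraboloids. Compact solutions are unique and regular for this power \cite{andrews00}. The ancient ones are ellipsoids by \cite{lt} for $n\ge2$, and by \cite{chen,ivaki} for $n=1$.
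\end{proof}

\end{document}
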